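# De Giorgi's Conjecture for a Non-Local Phase Transition Model with General Kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study entire minimisers of a non-local Ginzburg–Landau energy with a radial interaction kernel, which may be integrable or singular. It is proved that minimisers depend on only one variable in dimension $d\le 7$, and that the same holds for monotone solutions joining the two wells in dimension $d\le 8$. This is the non-local analogue of Savin's theorem on De Giorgi's conjecture. It covers compactly supported kernels and the mean field Ising equation $u=\tanh(\beta J*u)$. The main tool is a version of the $\Gamma$-convergence to the perimeter with an algebraic error.

## 1 Introduction

A double well energy produces a thin transition layer between two phases, and it is a basic question whether this layer must be planar. De Giorgi conjectured that, for $d\le 8$, bounded solutions of $\Delta u=u^3-u$ in $\mathbb R^d$ that are strictly monotone in one direction depend on only one variable. Savin [21] proved this for solutions that tend to the two wells along that direction. He also proved the corresponding statement for minimisers when $d\le7$.

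In statistical mechanics, and in the large data limit of graph based labelling methods, the Dirichlet energy is replaced by a non-local interaction. Typically the kernel is bounded and has short range. For such kernels the analogue of Savin's theorem has, as far as we know, remained open. The known proofs for the fractional Laplacian rely on its extension problem or on the homogeneity of its kernel.

We settle this problem, starting from the idea in the work of Cristoferi and Thorpe [13], which builds on Alberti and Bellettini [2, 3]. At large scales the non-local energy acts as a perimeter, whose density is given by a cell problem with a monotone one-dimensional solution. In [13] this is used to prove that a labelling method is consistent. Here we make the comparison quantitative and apply it at every scale. Any algebraic rate forces the layer to have the same asymptotic normal at all of its points, and exact symmetry then follows from the maximum principle.

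The paper is organised as follows. The model and its limit are defined in Sections 1.1 and 1.2, the results are stated in Section 1.3, and earlier work is discussed in Section 1.4. Section 2 collects background material. Section 3 contains the quantitative comparison with the perimeter. Symmetry is proved for asymptotically flat minimisers in Section 4, and in low dimensions in Section 5.

### 1.1 The Non-Local Model

Let $d\ge2$, let $\eta\ge0$ be a kernel and let $V$ be a potential on $[-1,1]$.

**Definition 1.1.** For a measurable function $u:\mathbb R^d\to[-1,1]$ and a ball $B$, set
$$
\mathcal F(u,B):=\iint_{\mathbb R^{2d}\setminus(B^c\times B^c)}\eta(x-y)|u(x)-u(y)|^2\,dx\,dy+\int_BV(u)\,dx .
$$
We call $u$ a *minimiser* if, for every ball $B$, we have $\mathcal F(u,B)<\infty$ and $\mathcal F(u,B)\le\mathcal F(w,B)$ for all $w:\mathbb R^d\to[-1,1]$ equal to $u$ outside $B$. We call $u$ a *solution* if, in the sense of distributions,
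$$
Lu+V'(u)=0,\qquad Lu(x):=2\int_{\mathbb R^d}\eta(h)\big(2u(x)-u(x+h)-u(x-h)\big)\,dh. \tag{1.1}
$$
We say that $u$ is *one-dimensional* if $u(x)=\bar u(x\cdot\nu)$ for some unit vector $\nu$ and some monotone function $\bar u$.

The energy density of $u$ is
$$
e_u(x):=\int_{\mathbb R^d}\eta(h)|u(x+h)-u(x)|^2\,dh+V(u(x)).
$$

### 1.2 The Large Scale Model

We identify a function $f:\mathbb R\to[-1,1]$ with $x\mapsto f(x_d)$. The *cell problem* is
$$
\sigma:=\inf\Big\{\int_{\mathbb R}e_f(\tau)\,d\tau\ :\ f(\pm\infty)=\pm1\Big\}.
$$
The limit of the rescaled energies is $\sigma$ times the perimeter $P$. We compare minimisers of $\mathcal F$ with the following sets.

**Definition 1.2.** Let $\Lambda\ge0$. A set $F$ of finite perimeter in a ball $B$ is a *$\Lambda$-minimiser* in $B$ if $P(F;B)\le P(G;B)+\Lambda|F\triangle G|$ whenever $F\triangle G\Subset B$.

### 1.3 Main Results

The potential satisfies the following.

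- **(B1)** $V\in C^3([-1,1])$, $V>0$ in $(-1,1)$, and $V(\pm1)=V'(\pm1)=0$.
- **(B2)** $V''(\pm1)>0$.

The kernel $\eta:\mathbb R^d\setminus\{0\}\to[0,\infty)$ satisfies the following.

- **(C1)** $\eta$ is radial and lower semicontinuous.
- **(C2)** $\int_{|h|<1}|h|^2\eta(h)\,dh<\infty$, and there is $\gamma\in(0,1)$ such that $\eta(h)\le C|h|^{-d-1-\gamma}$ for $|h|\ge1$.
- **(C3)** $4\int\eta>\max(-V'')$, where the integral may be infinite.

Assumption (C3) is automatic for non-integrable kernels. For integrable kernels it is the usual condition that makes transition layers continuous, see [8].

**Theorem 1.3.** *Assume (B1-2) and (C1-3). Then $u$ is one-dimensional in each of the following cases:*

- *(minimisers) $d\le7$ and $u$ is a minimiser;*
- *(monotone solutions) $d\le8$, $u$ is a solution, $u$ is non-decreasing in $x_d$, and $u(x',x_d)\to\pm1$ as $x_d\to\pm\infty$ for every $x'$;*
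- *(flat minimisers) $d\ge 2$ is arbitrary, $u$ is a minimiser, and $R_n^{-1}\{u>0\}$ converges in $L^1_{\rm loc}$ to a half-space for some sequence $R_n\to\infty$.*

The proof rests on the next result, which holds in every dimension.

**Theorem 1.4.** *Assume (B1-2) and (C1-3). There are $\alpha\in(0,1)$ and $C,R_0>0$, depending only on $d,\eta,V$, with the following property. For every minimiser $u$, every $x\in\mathbb R^d$ and every $R\ge R_0$, there is a $CR^{-\alpha}$-minimiser $F$ in $B_1$ such that*
$$
\big|\big(F\,\triangle\,R^{-1}(\{u>0\}-x)\big)\cap B_1\big|\le CR^{-\alpha}.
$$

The argument has three parts.

1. We compare the energy density from above and from below with $\sigma|\nabla\varphi|$, where $\varphi$ is a phase function mollified at an intermediate scale. Both inequalities are pointwise and have algebraic errors. This gives Theorem 1.4.
2. The regularity of $\Lambda$-minimisers then gives an improvement of flatness with an error that is summable over scales. Hence there is a single direction $\nu$ such that, seen from any of its points, the layer grows sublinearly in the direction $\nu$.
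3. By sliding, $u$ is monotone in every direction $e$ with $e\cdot\nu>0$.

No Harnack inequality for the level sets is needed.

**Corollary 1.5.** *Let $d\le8$ and $\beta>1$, and let $m>0$ solve $m=\tanh(\beta m)$. Let $J$ be a probability density satisfying (C1-2). Suppose that $u:\mathbb R^d\to[-m,m]$ solves $u=\tanh(\beta J*u)$, is non-decreasing in $x_d$, and tends to $\pm m$ as $x_d\to\pm\infty$. Then $u$ depends on only one variable.*

**Remark 1.6.** The assumptions allow indicator functions of open balls and Gaussians (with enough mass), truncated or tempered singular kernels, and all radial lower semicontinuous kernels comparable to $|h|^{-d-2s}$ with $\frac12<s<1$. We do not treat non-radial kernels, and we keep Savin's hypothesis on the limits of monotone solutions. The bounds on $d$ come from the theory of minimal cones. We do not construct counterexamples in higher dimensions.

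### 1.4 Related Works

For the Laplacian, De Giorgi's conjecture was proved by Ghoussoub and Gui [17] for $d=2$ and by Ambrosio and Cabré [4] for $d=3$. Savin [21] treated $d\le 8$ under the limit hypothesis, and del Pino, Kowalczyk and Wei [14] gave counterexamples for $d\ge9$. Wang [24] gave a second proof of Savin's theorem by a decay of excess followed by sliding. That scheme is the closest to ours. Its decay estimate relies on tools for the local equation, such as Modica's inequality and the monotonicity formula, which we do not use.

For $(-\Delta)^s$, the analogue of Savin's theorem is due to Savin [22] when $s\ge\frac12$. Dipierro, Serra and Valdinoci [15] proved an improvement of flatness for homogeneous kernels with $s<\frac12$, a regime that is excluded by (C2). For other kernels the results we know of are low dimensional. Hamel, Ros-Oton, Sire and Valdinoci [19] treat compactly supported kernels in the plane, and Cabré and Serra [10] treat sums of fractional Laplacians for $d\le3$. We know of no earlier result of this type for $d\ge4$ for any kernel satisfying (C2), other than that of the fractional Laplacian.

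Several ingredients are borrowed.

- The thresholding argument for compactness, and the use of Lipschitz recovery sequences with a layer of controlled width, follow [13].
- The lower bound is a localised calibration in the spirit of [3]. For calibrations built from monotone families of solutions see [1, 9].
- The density estimate is of the type introduced by Caffarelli and Córdoba [11], see also [23].
- The penalisation in Section 3.5 is the selection principle of Cicalese and Leonardi [12].
- Deducing large scale regularity from a rate of convergence is an idea from homogenisation [6, 5].
- The sliding argument is that of [7].

## 2 Background

### 2.1 Notation

From now on (B1-2) and (C1-3) are in force. The positive constants $c,C,R_0$ depend only on $d,\eta,V$ and may change from line to line. We write $B_R=B_R(0)$ and $H_{x,\nu}:=\{y:(y-x)\cdot\nu>0\}$. We fix a smooth radial probability density $\rho$ supported in $B_1$, and set $\rho_\ell:=\ell^{-d}\rho(\cdot/\ell)$.

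By (B1-2),
$$c(1-|t|)^2\le V(t)\le C(1-|t|)^2 .$$
Fix $\delta\in(0,\frac14)$ such that $V''>0$ on $I_+:=[1-2\delta,1]$ and on $I_-:=[-1,-1+2\delta]$. For a function $u$ we write
$$E:=\{u>0\},\qquad \Sigma:=\{|u|\le1-\delta\}.$$
By (C2), for $T\ge1$,
$$
\int\eta\,|h|\min(|h|,1)\,dh\le C,\qquad \int_{|h|>T}\eta\,|h|\,dh\le CT^{-\gamma},\qquad\int_{|h|\le T}\eta\,|h|^2\,dh\le CT^{1-\gamma}. \tag{2.1}
$$

If $V$ is extended by zero, it is $C^1$ on $\mathbb R$, and truncation at $\pm1$ does not increase the energy. Hence minimisers are solutions.

### 2.2 Sets of finite perimeter

We use the following classical facts, see [20, Part III].

**Theorem 2.1.**

1. *If $F_n$ are $\Lambda_n$-minimisers in a ball $B$ and $\Lambda_n\to0$, then a subsequence converges in $L^1_{\rm loc}(B)$ to a $0$-minimiser.*
2. *There are $\varepsilon_0,C>0$ with the following property. Let $F$ be a $\Lambda$-minimiser in $B_1$ with $\omega:=\Lambda+|(F\triangle H_{0,e_d})\cap B_1|\le\varepsilon_0$. Then $F$ coincides a.e. in $B_{1/4}$ with $\{y_d>g(y')\}$, where $\|g\|_{C^{1,1/4}(|y'|<1/4)}\le C\omega$.*
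3. *If $F$ is a $0$-minimiser in every ball, then $R_n^{-1}F$ converges in $L^1_{\rm loc}$ to a minimising cone for some $R_n\to\infty$. A minimising cone with non-empty boundary is a half-space if $d\le7$, and has a smooth boundary away from the origin if $d=8$.*

We recall why the bound in (2) is linear in $\omega$. By compactness and the regularity theorem [20, Chapter 26], the boundary is a graph with small $C^{1,1/4}$ norm over a larger disc. The function $g$ solves $\operatorname{div}(A\nabla g)=f$, where $A=(1+|\nabla g|^2)^{-1/2}\in C^{0,1/4}$ and $|f|\le\Lambda$. Interior linear estimates [18, Chapter 8] then bound its norm by $C(\|g\|_{L^1}+\Lambda)\le C\omega$.

The next fact is also classical.

**Lemma 2.2.** *Let $K\subset\mathbb R^8$ be a minimising cone with non-empty boundary, such that $K+te_8\subset K$ for all $t>0$. Then $K$ is a half-space.*

*Proof.* The set $M=\partial K\cap\mathbb S^7$ is a smooth closed minimal hypersurface, and is therefore connected [16]. The last component $w$ of the inner normal of $K$ is non-negative and solves $\Delta_Mw+|A_M|^2w=0$. By the strong maximum principle, either $w>0$ or $w\equiv0$. In the first case, integration over $M$ gives $A_M\equiv0$. In the second case $K$ is a cylinder over a minimising cone in $\mathbb R^7$. ∎

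### 2.3 The cell problem

**Theorem 2.3** ([3, Theorem 2.4]). *If the kernel is non-negative, even and integrable, with finite first moment, then the infimum in the cell problem is attained by a non-decreasing function.*

We also need an elementary inequality.

**Lemma 2.4.** *Let $f,g\in C^1(\mathbb R)$ be bounded and non-decreasing, and let $s,t,\tau\in[-\infty,\infty]$. Then*
$$
(f(s)-g(t))^2\ge(f(\tau)-g(\tau))^2+2\int_\tau^s(f-g)f'+2\int_\tau^t(g-f)g',
$$
*with equality if $s=t$.*

*Proof.* The difference of the two sides vanishes at $s=t$. Differentiating in $s$ shows that it equals $2\int_t^s(g(r)-g(t))f'(r)\,dr$, which is non-negative. ∎

## 3 Quantitative Convergence of the Non-Local Model

This section is devoted to the proof of Theorem 1.4.

### 3.1 Preliminary results

**Lemma 3.1.** *Every solution belongs to $C^{1,1}$ and satisfies $\|\nabla u\|_{L^\infty}+\|\nabla^2u\|_{L^\infty}\le C$.*

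*Proof.* By (C1) and (C3) there is an even function $k\in C_c^\infty(\mathbb R^d\setminus\{0\})$ with $0\le k\le4\eta$ and $\mu:=\int k>\max(-V'')$. Let $L'$ be the operator in (1.1) with kernel $\eta-k/4$, and set $G(t):=\mu t+V'(t)$. Then $0<c_0\le G'\le c_1$ and
$$L'u+G(u)=k*u .$$

*Step 1.* Suppose that $w$ is bounded and $L'w+b(x)w=f$, with $c_0\le b\le c_1$. We claim that $\|w\|_\infty\le\|f\|_\infty/c_0$.

Write the equation as $L'w+c_1w=f+(c_1-b)w$, and mollify it. Along a maximising sequence for the mollified function, the lower limit of $L'$ applied to it is non-negative. This is seen by translating and passing to a limit that attains its maximum. Arguing in the same way for $-w$ and removing the mollification, we get
$$c_1\|w\|_\infty\le\|f\|_\infty+(c_1-c_0)\|w\|_\infty,$$
which is the claim.

*Step 2.* Apply Step 1 to $w=u(\cdot+z)-u$, with $b$ a difference quotient of $G$ and $f=(k(\cdot+z)-k)*u$. This gives $|w|\le C|z|$.

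Next take $w=u(\cdot+z)+u(\cdot-z)-2u$. Since $u$ is Lipschitz and $G\in C^2$, we have $L'w+G'(u)w=O(|z|^2)$. Hence $|w|\le C|z|^2$. ∎

In particular (1.1) holds pointwise. Every sequence of solutions has a subsequence that converges locally uniformly to a solution.

**Lemma 3.2.** *Let $u,v$ be solutions.*

1. *If $u\le v$, with equality at some point, then $u\equiv v$.*
2. *Suppose that, at every point where $u>v$, the two values both lie in $I_+$ or both lie in $I_-$. Then $u\le v$.*

*Proof.* (1) At a contact point $x$ we have $L(v-u)(x)=0$, so $u=v$ on $x+\{\eta>0\}$. The set $\{\eta>0\}$ is open, symmetric and non-empty. Applying the observation twice shows that the contact set is open. It is also closed.

(2) Suppose that $\sup(u-v)>0$, and translate along a maximising sequence. We obtain solutions $\bar u,\bar v$ such that $\bar u-\bar v$ has a positive maximum at $0$, and both values at $0$ lie in the same interval $I_\pm$. Then $L(\bar u-\bar v)(0)\ge0$ and $V'(\bar u(0))>V'(\bar v(0))$. This contradicts (1.1). ∎

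Comparing with the constants $\pm1$, we see that a solution with $\Sigma=\emptyset$ is constant.

**Lemma 3.3.** *The cell problem has a minimiser $q$ that is a strictly increasing solution with $q(0)=0$. For $T\ge R_0$ there is a non-decreasing function $q_T:\mathbb R\to[-1,1]$ such that*
$$
\operatorname{Lip}(q_T)\le C,\qquad q_T(\tau)=\pm1\ \text{ for }\pm\tau\ge T,\qquad\int_{\mathbb R}e_{q_T}\le\sigma+CT^{-1/2}.
$$

*Proof.* *Step 1.* By (2.1), $\sigma<\infty$. Let $q^j$ be given by Theorem 2.3 for the kernel $\eta\chi_{\{|h|>1/j\}}$, translated so that it changes sign at $0$. Its energy for that kernel is at most $\sigma$. By Helly's theorem and Fatou's lemma, a subsequence converges pointwise to a non-decreasing function $q$ with $\int e_q\le\sigma$ and $\tau q(\tau)\ge0$.

Since $V(q)$ is integrable, $q(\pm\infty)=\pm1$. Thus $q$ is a minimiser, hence a solution, hence $C^{1,1}$. Lemma 3.2(1), applied to $q$ and its translates, shows that it is strictly increasing.

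*Step 2.* Let $\lambda:=\max\{1-q(T),1+q(-T)\}$. By monotonicity, $cT\lambda^2\le\int V(q)\le\sigma$. Let $q_T$ be the truncation of $q/(1-\lambda)$ to $[-1,1]$.

The non-local term increases at most by the factor $(1-\lambda)^{-2}$. Where $q\in I_\pm$ we have $V(q_T)\le V(q)$. On the remaining bounded interval we have $V(q_T)\le V(q)+C\lambda$. ∎

### 3.2 Compactness

Set $\xi_r(x):=\min\{1,(r-|x|)_+\}$. Then
$$
|\xi_r(x+h)-\xi_r(x)|\le\min(|h|,1),\qquad\int_{\mathbb R}|\xi_r(x+h)-\xi_r(x)|\,dr\le|h|. \tag{3.1}
$$
For $R\ge4$ define $\zeta:=R^{-1}\int_{2R}^{3R}\xi_r\,dr$. This function equals $1$ on $B_{2R-1}$, vanishes outside $B_{3R}$, and is $R^{-1}$-Lipschitz. For points $x$ and $y=x+h$ we write $Df:=f(y)-f(x)$.

**Lemma 3.4.** *Let $u$ be a minimiser, and let $v:\mathbb R^d\to[-1,1]$ satisfy $\operatorname{Lip}(v)\le C$. Then*
$$
\int\zeta e_u\le\int\zeta e_v+\frac CR\int_{B_{4R}\setminus B_{3R/2}}|u-v|+CR^{d-1-\gamma}.
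$$

*Proof.* Let $\xi=\xi_r$ and $w:=\xi v+(1-\xi)u$. Then
$$Dw=\xi(x)Dv+(1-\xi(x))Du+(v-u)(y)\,D\xi .$$
Each term is bounded by $C\min(|h|,1)$. By convexity of the square, and since $V$ is Lipschitz,
$$
\begin{aligned}
|Dw|^2&\le\xi(x)|Dv|^2+(1-\xi(x))|Du|^2+C\min(|h|,1)\,|D\xi|\,|u-v|(y),\\
V(w)&\le\xi V(v)+(1-\xi)V(u)+C\xi(1-\xi)|u-v|.
\end{aligned}
$$
The minimality of $u$ therefore gives
$$
\int\xi e_u\le\int\xi e_v+C\iint\eta(h)\min(|h|,1)\,|D\xi|\,|u-v|(y)\,dy\,dh+C\int_{B_r\setminus B_{r-1}}|u-v|.
$$
We average over $r\in(2R,3R)$. If $|h|\le R/4$, then $D\xi\ne0$ forces $y\in B_{4R}\setminus B_{3R/2}$, and we use (3.1) and (2.1). The range $|h|>R/4$ contributes at most $CR^d\int_{|h|>R/4}\eta\le CR^{d-1-\gamma}$. ∎

Let $\Theta$ be the truncation of $u+\frac12$ to $[0,1]$. Since $u$ is Lipschitz, and $V\ge c$ on $[-\frac12,\frac12]$,
$$
|\nabla\Theta|+|\Theta-\chi_E|\le CV(u). \tag{3.2}
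$$

**Corollary 3.5.** *If $u$ is a minimiser, $R\ge4$ and $1\le\ell\le R$, then*
$$
\int_{B_R}e_u\le CR^{d-1},\qquad\int_{B_R}(1-|u|)\le CR^{d-1/2},\qquad\int_{B_R}|\rho_\ell*\chi_E-\chi_E|\le C\ell R^{d-1}.
$$

*Proof.* The first bound is Lemma 3.4 with $v\equiv-1$. The second follows from the first by the Cauchy–Schwarz inequality. The third follows from the first and (3.2). ∎

The next lemma converts $L^1$ information into pointwise information.

**Lemma 3.6.** *Let $u$ be a minimiser and let $R\ge R_0$. If $u(x)\ge-1+\delta$, then $|E\cap B_R(x)|\ge cR^d$. If $u(x)\le1-\delta$, then $|B_R(x)\setminus E|\ge cR^d$.*

*Proof.* By symmetry it suffices to prove the first statement, with $x=0$. Set
$$a:=1+u,\qquad M(R):=\int_{B_R}a^2,\qquad Q(R):=\int_{B_R}V(u).$$
By Lemma 3.1, $M(1)\ge c$.

*Step 1.* Let $\xi=\xi_r$ and $w:=u-\xi^2a$. Then $Dw=(1-\xi(x)^2)Du-a(y)D(\xi^2)$, and Young's inequality gives
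$$
|Dw|^2-|Du|^2\le\Big(\tfrac14\big(\xi(x)^2+\xi(y)^2\big)-\xi(x)^2\Big)|Du|^2+C|D\xi|^2a(y)^2 .
$$
By symmetry in $x$ and $y$, the first term on the right has a non-positive integral against $\eta$. Moreover, $V(w)=0$ in $B_{r-1}$ and $V(w)\le Ca^2$ everywhere. Minimality yields
$$
Q(r-1)\le C\int_{B_r\setminus B_{r-1}}a^2+C\iint\eta(h)|D\xi|^2a(y)^2\,dy\,dh .
$$
Let $R\ge3$ and average over $r\in(R+1,2R)$. For $y\in B_{3R}$ we use (3.1) and (2.1), and for the other $y$ we use the pointwise bound in (C2). We obtain
$$
Q(R)\le\frac CRM(3R)+CR^d\int_{|y|>3R}\frac{a(y)^2}{|y|^{d+1+\gamma}}\,dy. \tag{3.3}
$$

*Step 2.* Suppose that $M(R)\le|B_R|/8$. Then $\Theta$ vanishes on at least half of $B_R$. By the Sobolev–Poincaré inequality and (3.2),
$$\|\Theta\|_{L^{d/(d-1)}(B_R)}\le CQ(R).$$
Since $a^2\le C(\Theta^{d/(d-1)}+V(u))$, it follows that $M(R)\le C(Q(R)^{d/(d-1)}+Q(R))$. As $M(R)\ge c$, we get $Q(R)\ge c$, and therefore $M(R)^{(d-1)/d}\le CQ(R)$.

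Set $\theta_j:=3^{-jd}M(3^j)$. Combining with (3.3), whenever $j\ge1$ and $\theta_j\le|B_1|/8$ we have
$$
\theta_j^{(d-1)/d}\le C\Big(\theta_{j+1}+\sum_{k\ge2}3^{-k}\,3^{-\gamma(j+k)}\theta_{j+k}\Big). \tag{3.4}
$$

*Step 3.* Let $\theta_*>0$ be a small constant. Suppose that $\theta_N\le\theta_*$, where $N$ is so large that $4|B_1|3^{-\gamma N}\le\theta_*$. We show by downward induction that $\theta_j\le\theta_*2^{j-N}$ for $1\le j\le N$.

Assume this for the indices $j+1,\dots,N$. Then $\theta_j\le3^d\theta_{j+1}\le|B_1|/8$, so (3.4) applies. For $i>N$ we have $3^{-\gamma i}\theta_i\le\theta_*\le\theta_*2^{i-N}$. Hence the right side of (3.4) is at most $C\theta_*2^{j-N}$. For small $\theta_*$ this gives
$$\theta_j\le(C\theta_*2^{j-N})^{d/(d-1)}\le\theta_*2^{j-N}.$$

Taking $j=1$ contradicts $M(1)\ge c$ if $N$ is large. So $M(R)\ge cR^d$ for $R\ge R_0$. Finally, $a^2\le4\chi_E+CV(u)$, and we conclude by Corollary 3.5. ∎

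### 3.3 The Liminf Inequality

**Proposition 3.7.** *There is a non-decreasing Lipschitz function $\psi:[-1,1]\to[0,1]$, with $\psi(-1)=0$ and $\psi(1)=1$, such that for every measurable $u:\mathbb R^d\to[-1,1]$ and every $\ell\ge1$,*
$$
\sigma\,|\nabla(\rho_\ell*\psi(u))|\le\rho_\ell*e_u+C\ell^{-1-\gamma}\qquad\text{in }\mathbb R^d.
$$

*Proof.* *Step 1.* For $a\in\mathbb R$ define $A_a:[-1,1]\to\mathbb R$ by
$$
A_a(q(\tau)):=2\int_{-\infty}^\tau\big(q(s)-q(s-a)\big)q'(s)\,ds .
$$
Then $A_a(-1)=0$ and $|A_a|+|A_a'|\le C\min(|a|,1)$, and $A_a'$ has the sign of $a$. Lemma 2.4, with $f=q$, $g=q(\cdot-a)$ and base point $-\infty$, gives
$$
(t'-t)^2\ge A_a(t')+A_{-a}(t)\qquad\text{for all }t,t'\in[-1,1], \tag{3.5}
$$
with equality when $t'=q(\tau+a)$ and $t=q(\tau)$. In particular $S_a:=-(A_a+A_{-a})\ge0$.

Let $\nu$ be a unit vector. Multiplying the equation for $q$ by $q'$, integrating, and using that $\eta$ is radial, we find
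$$V(t)=\int\eta(h)S_{h\cdot\nu}(t)\,dh .$$
Consequently
$$
e_u(x)=\int\eta(h)\Big[|u(x+h)-u(x)|^2+S_{h\cdot\nu}(u(x))\Big]dh .
$$
The bracket is non-negative. By (3.5) it is also at least
$$A_{h\cdot\nu}(u(x+h))-A_{h\cdot\nu}(u(x)),$$
with equality if $u(x)=q(x\cdot\nu)$.

*Step 2.* Define
$$\psi(t):=\frac1\sigma\int\eta(h)\,h_d\,A_{h_d}(t)\,dh .$$
By (2.1), $\psi$ is Lipschitz. It is non-decreasing and $\psi(-1)=0$. Integrate the equality case of Step 1 along a line. By Tonelli's theorem,
$$
\sigma=\int\eta(h)\int_{\mathbb R}\big[A_{h_d}(q(\tau+h_d))-A_{h_d}(q(\tau))\big]d\tau\,dh=\int\eta(h)\,h_d\,A_{h_d}(1)\,dh,
$$
so $\psi(1)=1$. By radial symmetry, $\int\eta(h)\,h\,A_{h\cdot\nu}(t)\,dh=\sigma\psi(t)\nu$.

*Step 3.* Fix $x_0$ and let $\phi:=\rho_\ell(x_0-\cdot)$. Use Step 1, integrating first in $x$ for fixed $h$. This gives
$$
\int\phi\,e_u\ge\int\eta(h)\int\big(\phi(x-h)-\phi(x)\big)A_{h\cdot\nu}(u(x))\,dx\,dh .
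$$
We have
$$\|\phi(\cdot-h)-\phi+h\cdot\nabla\phi\|_{L^1}\le C\min(|h|^2\ell^{-2},|h|\ell^{-1}).$$
By (2.1), replacing $\phi(x-h)-\phi(x)$ with $-h\cdot\nabla\phi(x)$ costs at most $C\ell^{-1-\gamma}$. Hence
$$
\rho_\ell*e_u(x_0)\ge\sigma\,\partial_\nu(\rho_\ell*\psi(u))(x_0)-C\ell^{-1-\gamma}.
$$
We conclude by maximising over $\nu$. ∎

### 3.4 The Limsup Inequality

**Proposition 3.8.** *Let $\ell\ge R_0$ and $\varphi=\rho_\ell*\chi_F$, where $F$ is measurable. There are functions $v_t:\mathbb R^d\to[-1,1]$, $t\in(0,1)$, with $\operatorname{Lip}(v_t)\le C$, such that for every $x$,*
$$
\int_0^1e_{v_t}(x)\,dt\le\sigma|\nabla\varphi(x)|+C\ell^{-1-\gamma/16},\qquad
\int_0^1\big|v_t(x)-(2\chi_{\{\varphi>t\}}(x)-1)\big|\,dt\le C\ell^{-7/8}.
$$

*Proof.* *Step 1.* Set
$$
T:=\ell^{1/8},\qquad\omega:=\big(|\nabla\varphi|^2+\ell^{-5/2}\big)^{1/2},\qquad z_t:=\frac{\varphi-t}{\omega},\qquad v_t:=q_T(z_t).
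$$
Since $|\nabla\varphi|\le C\ell^{-1}$ and $|\nabla^2\varphi|\le C\ell^{-2}$, we have
$$\ell^{-5/4}\le\omega\le C\ell^{-1},\qquad|\nabla\log\omega|\le C\ell^{-3/4}.$$
It follows that $|\nabla z_t|\le2$ wherever $|z_t|\le T$, so $\operatorname{Lip}(v_t)\le C$. Moreover, $v_t(x)=\operatorname{sign}(\varphi(x)-t)$ unless $|t-\varphi(x)|\le CT/\ell$. This proves the second estimate.

*Step 2.* Let $|h|>T$. Then $v_t(x+h)\ne v_t(x)$ only if $t$ lies between $\varphi(x)$ and $\varphi(x+h)$, or within $CT/\ell$ of one of these values. Such $t$ form a set of measure at most $C|h|/\ell$. By (2.1), these $h$ contribute at most $CT^{-\gamma}/\ell$ to $\int_0^1e_{v_t}(x)\,dt$.

*Step 3.* Let $|h|\le T$. Write $\tau:=z_t(x)$ and $b:=\nabla\varphi(x)/\omega(x)$, so that $|b|\le1$. By Taylor's formula,
$$
z_t(x+h)=\big(1+O(|h|\ell^{-3/4})\big)\big(\tau+b\cdot h+O(|h|^2\ell^{-3/4})\big).
$$
If $|\tau|>4T$, then $v_t(x+h)=v_t(x)$. If $|\tau|\le4T$, then $|z_t(x+h)-\tau-b\cdot h|\le C|h|T\ell^{-3/4}$, and so
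$$
|v_t(x+h)-v_t(x)|^2\le|q_T(\tau+b\cdot h)-q_T(\tau)|^2+C|h|^2T\ell^{-3/4}.
$$
Since $q_T$ is monotone, replacing $b$ by a unit vector in the same direction can only increase the right side. We change variables, with $|dt|=\omega(x)\,|d\tau|$, and use radial symmetry, (2.1) and Lemma 3.3. Together with Step 2 this gives
$$
\int_0^1e_{v_t}(x)\,dt\le\omega(x)\big(\sigma+CT^{-1/2}+CT^3\ell^{-3/4}\big)+CT^{-\gamma}\ell^{-1}.
$$
The first estimate follows, because $\omega\le|\nabla\varphi|+\ell^{-5/4}\le C\ell^{-1}$. ∎

### 3.5 Approximation of Minimisers

*Proof of Theorem 1.4.* We may take $x=0$. Set
$$\kappa:=\gamma/64,\qquad\ell:=R^{1-\kappa},\qquad\lambda:=R^{-\kappa/2}.$$
Then $R^d\ell^{-1-\gamma/16}\le R^{d-1-\kappa}$. We take $R$ so large that $R_0\le\ell\le R/4$ and $\lambda\le\frac14$.

*Step 1. Choice of a set.* Let $W:=\rho_\ell*\psi(u)$, and let $\tilde\zeta:=\rho_\ell*\zeta$, with $\zeta$ as in Section 3.2. Since $|\psi(u)-\chi_E|\le C(1-|u|)$, Corollary 3.5 gives
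$$\|W-\chi_E\|_{L^1(B_{5R})}\le CR^{d-\kappa}.$$
The function $\rho_\ell*\tilde\zeta-\zeta$ is supported in $B_{4R}$ and bounded by $2\ell/R$. Proposition 3.7 and Corollary 3.5 therefore give
$$
\sigma\int\tilde\zeta|\nabla W|\le\int\zeta e_u+CR^{d-1-\kappa}\le CR^{d-1}.
$$
By the coarea formula there is $s\in(\lambda,1-\lambda)$ such that $E_R:=\{W>s\}$ has locally finite perimeter and
$$
\sigma\int\tilde\zeta\,d|D\chi_{E_R}|\le\frac{\sigma}{1-2\lambda}\int\tilde\zeta|\nabla W|\le\int\zeta e_u+C\lambda R^{d-1}. \tag{3.6}
$$
Here $|D\chi_{E_R}|$ is the perimeter measure. Since $|W-\chi_E|\ge\lambda$ on $E_R\triangle E$, we also have
$$
|(E_R\triangle E)\cap B_{5R}|\le C\lambda R^d. \tag{3.7}
$$

*Step 2. Almost minimality.* Let $F$ have locally finite perimeter, with $F\triangle E_R\Subset B_R$. Let $\varphi$ and $v_t$ be as in Proposition 3.8. On $A:=B_{4R}\setminus B_{3R/2}$ we have $\varphi=\rho_\ell*\chi_{E_R}$. By (3.7) and Corollary 3.5,
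$$\|\varphi-\chi_E\|_{L^1(A)}\le C\lambda R^d .$$
We use the identity $\int_0^1|\chi_{\{\varphi>t\}}-\chi_E|\,dt=|\varphi-\chi_E|$, the second estimate of Proposition 3.8, and Corollary 3.5. They give
$$\int_0^1\|u-v_t\|_{L^1(A)}\,dt\le C\lambda R^d .$$
Now apply Lemma 3.4 to $v_t$ and integrate in $t$:
$$
\int\zeta e_u\le\sigma\int\zeta|\nabla\varphi|+C\lambda R^{d-1}\le\sigma\int\tilde\zeta\,d|D\chi_F|+C\lambda R^{d-1}.
$$
We have $\tilde\zeta=1$ on $B_R$, and the two perimeter measures agree outside a compact subset of $B_R$. Combining with (3.6),
$$
P(E_R;B_R)\le P(F;B_R)+C\lambda R^{d-1}. \tag{3.8}
$$

*Step 3. Selection.* Let $G:=(2/R)E_R$. By (3.8), $G$ minimises the perimeter in $B_2$ up to an additive error $\varepsilon:=C\lambda$. By the direct method, there is a set $F$ that minimises
$$P(F;B_2)+\sqrt\varepsilon\,|F\triangle G|$$
among sets with $F\triangle G\subset\overline B_1$. By the triangle inequality, $F$ is a $\sqrt\varepsilon$-minimiser in $B_1$. Furthermore,
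$$
P(F;B_2)+\sqrt\varepsilon\,|F\triangle G|\le P(G;B_2)\le P(F;B_2)+\varepsilon,
$$
so $|F\triangle G|\le\sqrt\varepsilon$. Together with (3.7), this proves the theorem at the scale $R/2$, with $\alpha=\kappa/4$. ∎

## 4 Symmetry of Flat Minimisers

In this section we prove the third case of Theorem 1.3. Let $u$ be a minimiser. We may assume that $\Sigma\neq\emptyset$, since otherwise $u$ is constant.

### 4.1 Improvement of Flatness

For $x\in\Sigma$ define
$$
f(x,R):=\min_{|\nu|=1}R^{-d}\big|(E\triangle H_{x,\nu})\cap B_R(x)\big| .
$$
Set $\alpha_1:=\alpha/d$.

**Lemma 4.1.** *There are $\vartheta\in(0,\frac14)$ and $\varepsilon_1,C_1,R_1>0$, depending only on $d,\eta,V$, such that for $x\in\Sigma$ and $R\ge R_1$,*
$$
f(x,R)\le\varepsilon_1\quad\Longrightarrow\quad f(x,\vartheta R)\le\tfrac12f(x,R)+C_1R^{-\alpha_1}.
$$

*Proof.* We may assume that $x=0$ and that the optimal normal is $e_d$. Let $F$ be given by Theorem 1.4. If $\varepsilon_1$ is small and $R_1$ is large, Theorem 2.1(2) applies with $\omega\le f(0,R)+CR^{-\alpha}$. We may also assume that $|g|\le\frac12$ and $|\nabla g|\le1$.

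The ball of radius $r:=|g(0)|/2$ centred at $0$ lies on one side of the graph of $g$. If $rR\ge R_0$, then Lemma 3.6 and Theorem 1.4 give $cr^d\le CR^{-\alpha}$. Otherwise $r\le R_0/R$. In both cases
$$|g(0)|\le CR^{-\alpha_1}.$$
Comparing $F$ in $B_\vartheta$ with the half-space $\{y_d>\nabla g(0)\cdot y'\}$, we find
$$
f(0,\vartheta R)\le C\vartheta^{-d}R^{-\alpha}+C\vartheta^{-1}|g(0)|+C\vartheta^{1/4}\omega .
$$
It remains to choose $\vartheta$ so that $C\vartheta^{1/4}\le\frac12$. ∎

**Proposition 4.2.** *Suppose that $R_n^{-1}E$ converges in $L^1_{\rm loc}$ to a half-space for some $R_n\to\infty$. Then there is a unit vector $\nu$ with the following property. For every unit vector $e$ with $e\cdot\nu>0$, there is $t_0>0$ such that*
$$
u(x+te)>1-\delta\quad\text{and}\quad u(x-te)<-1+\delta\qquad\text{for all }x\in\Sigma\text{ and }t\ge t_0. \tag{4.1}
$$

*Proof.* *Step 1.* Fix $x\in\Sigma$. The sets $R_n^{-1}(E-x)$ converge to the same half-space. By Lemma 3.6 its boundary contains the origin, so $f(x,R_n)\to0$.

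Enlarge $R_1$ so that $C_1R_1^{-\alpha_1}\le\varepsilon_1/2$. Then the condition $f\le\varepsilon_1$ is preserved when Lemma 4.1 is iterated. For large $n$, and as long as $\vartheta^jR_n\ge R_1$, we obtain
$$
f(x,\vartheta^jR_n)\le f(x,R_n)+2C_1(\vartheta^jR_n)^{-\alpha_1}.
$$
Given $R\ge R_1$, choose $j$ with $R\le\vartheta^jR_n<R/\vartheta$, and let $n\to\infty$. This yields
$$f(x,R)\le CR^{-\alpha_1}\qquad\text{for all }R\ge R_1,$$
where $C$ does not depend on $x$.

*Step 2.* Let $\nu(x,R)$ be an optimal normal. Since $|(H_{0,\nu}\triangle H_{0,\nu'})\cap B_1|\ge c|\nu-\nu'|$, Step 1 gives
$$|\nu(x,R)-\nu(x,R')|\le CR^{-\alpha_1}\qquad\text{for }R_1\le R\le R'\le2R .$$
Summing over dyadic scales shows that $\nu(x,R)$ has a limit $\nu$ as $R\to\infty$, and that
$$
|(E\triangle H_{x,\nu})\cap B_R(x)|\le CR^{d-\alpha_1}\qquad\text{for }R\ge R_1. \tag{4.2}
$$
Letting $R\to\infty$ in (4.2) shows that $\nu$ is the same for all $x\in\Sigma$.

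*Step 3.* Let $y=x+te$ and $r=t\,e\cdot\nu$, where $t$ is so large that $r\ge\max\{R_0,R_1\}$. Then $B_r(y)\subset H_{x,\nu}\cap B_{2t}(x)$. If $u(y)\le1-\delta$, then Lemma 3.6 and (4.2) give
$$c\,(t\,e\cdot\nu)^d\le Ct^{d-\alpha_1}.$$
This bounds $t$ independently of $x$. The second inequality in (4.1) is proved in the same way. ∎

### 4.2 The Sliding Argument

*Proof of Theorem 1.3 (Flat minimisers).* Let $\nu$ be as in Proposition 4.2. Fix a unit vector $e$ with $e\cdot\nu>0$, and write $u_t:=u(\cdot+te)$.

*Step 1.* We show that $u\le u_t$ for $t\ge2t_0$. Suppose that $u(x)>u(x+te)$. By (4.1), neither $x$ nor $x+te$ belongs to $\Sigma$.

If the two values had opposite signs, the segment between the two points would meet $\Sigma$. The meeting point would be at distance at least $t_0$ from one of the endpoints, which again contradicts (4.1). So both values lie in the same interval $I_\pm$, and Lemma 3.2(2) applies.

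*Step 2.* Let
$$t_*:=\inf\{t>0:u\le u_s\text{ for all }s\ge t\},$$
and suppose that $t_*>0$. By continuity, $u\le u_{t_*}$. We claim that $\inf_\Sigma(u_{t_*}-u)>0$.

Otherwise there are $x_n\in\Sigma$ such that $u(\cdot+x_n)$ converges to a solution $\bar u$ with $\bar u\le\bar u(\cdot+t_*e)$ and with equality at $0$. By Lemma 3.2(1), $\bar u$ is periodic with period $t_*e$. However, (4.1) gives $\bar u(kt_*e)\ge1-\delta$ and $\bar u(-kt_*e)\le-1+\delta$ for large integers $k$. This contradiction proves the claim.

*Step 3.* Since $u$ is Lipschitz, for all $t<t_*$ close enough to $t_*$ we have $u<u_t$ on $\Sigma$ and $u-u_t\le\delta$ everywhere. At a point where $u>u_t$ we then have $|u|>1-\delta$, so both values lie in the same interval $I_\pm$. Lemma 3.2(2) gives $u\le u_t$, which contradicts the definition of $t_*$.

Hence $t_*=0$, and $\partial_eu\ge0$ whenever $e\cdot\nu>0$. By continuity this also holds when $e\cdot\nu=0$. Applying it to $e$ and $-e$, we conclude that $u$ is a non-decreasing function of $x\cdot\nu$. ∎

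## 5 Symmetry in Low Dimensions

We first show that monotone solutions are minimisers, by the calibration argument of [1, 9].

**Lemma 5.1.** *Let $u$ be a solution that is non-decreasing in $x_d$ and tends to $\pm1$ as $x_d\to\pm\infty$. Then $u$ is a minimiser.*

*Proof.* Let $u^s:=u(\cdot+se_d)$. By Lemma 3.1, $\mathcal F(u,B)<\infty$ for every ball $B$. By Lemma 3.2(1), for each $x$ the map $s\mapsto u^s(x)$ is an increasing bijection from $[-\infty,\infty]$ onto $[-1,1]$. A competitor $w$ in $B$ can therefore be written as $w(x)=u^{s(x)}(x)$, with $s(x)=0$ outside $B$.

Lemma 2.4, with base point $0$, gives
$$
|w(x)-w(y)|^2-|u(x)-u(y)|^2\ge A(x,y)+A(y,x),
$$
where
$$A(x,y):=2\int_0^{s(x)}\big(u^s(x)-u^s(y)\big)\,\partial_su^s(x)\,ds .$$
Multiply by $\eta_\varepsilon(x-y)$, where $\eta_\varepsilon:=\eta\chi_{\{|h|>\varepsilon\}}$, and integrate. The right side becomes
$$\int_B\int_0^{s(x)}L_\varepsilon u^s(x)\,\partial_su^s(x)\,ds\,dx,$$
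where $L_\varepsilon$ is the operator with kernel $\eta_\varepsilon$.

By Lemma 3.1, $L_\varepsilon u\to-V'(u)$ uniformly as $\varepsilon\to0$. So this expression tends to $\int_B(V(u)-V(w))$. Applying monotone convergence to the two terms on the left side, we obtain $\mathcal F(w,B)\ge\mathcal F(u,B)$. ∎

*Proof of Theorem 1.3 (Minimisers and monotone solutions).* By Lemma 5.1, $u$ is a minimiser in both cases. We may assume that $0\in\Sigma$.

Apply Theorem 1.4 at the scales $kR_n$, for each $k\in\mathbb N$, and use Theorem 2.1(1). Along a subsequence, $R_n^{-1}E$ converges in $L^1_{\rm loc}$ to a set that minimises the perimeter in every ball. By Theorem 2.1(3) and a diagonal argument, we can choose $R_n\to\infty$ so that the limit is a minimising cone $K$. By Lemma 3.6, both $K$ and its complement have positive measure.

If $d\le7$, then $K$ is a half-space by Theorem 2.1(3). If $d=8$ and $u$ is monotone, then $K+te_8\subset K$ for $t>0$, and $K$ is a half-space by Lemma 2.2. In both cases the result follows from Section 4. ∎

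*Proof of Corollary 1.5.* The function $u/m$ solves (1.1) with
$$\eta=\frac J4,\qquad V'(t)=\frac{\operatorname{artanh}(mt)}{\beta m}-t,\qquad V(1)=0 .$$
The function $V'$ is odd, is strictly convex on $[0,1]$, and vanishes at $0$ and $1$. This gives (B1-2). Finally, $V''>-1=-4\int\eta$, which is (C3). Theorem 1.3 applies. ∎
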